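\documentclass[11pt]{article}
\usepackage{enumerate}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\bbD}{{\mathbb{D}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\htop}{h_{\rm top}}

\begin{document}
\title{Minimal $C^1$ Diffeomorphisms with Positive Entropy\\ in Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct minimal area-preserving $C^1$ diffeomorphisms of the two-dimensional torus with positive topological entropy, as well as $C^1$ pseudo-rotations of the disc with positive topological entropy. Hence Katok's theorem, by which positive entropy forces a $C^{1+\gamma}$ surface diffeomorphism to have horseshoes, is false in class $C^1$. The derivatives of our maps only barely fail to be H\"older continuous, and the maps on the torus are period maps of incompressible flows.
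\end{abstract}

\section{Introduction}

The relation between entropy and periodic orbits is a central theme of low-dimensional dynamics. One place where it arises is the periodic stirring of a planar fluid, whose particles move according to
\begin{equation}\label{1.1}
\dot z=v(z,t),
\end{equation}
with a velocity $v$ that is divergence-free and $1$-periodic in time. If $v$ and $\nabla v$ are continuous, then the flow map $f$ over one period is an area-preserving $C^1$ diffeomorphism. The usual explanation of chaotic stirring is that an iterate of $f$ stretches and folds some region across itself. This creates a horseshoe, and with it infinitely many periodic orbits. We study here whether this is the only possible explanation. Our domains will be the torus $\bbT^2=\bbR^2/\bbZ^2$ and the closed unit disc $\bbD$.

\begin{definition}\label{D.1.1}
Let $f$ be a homeomorphism of a compact surface.
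\begin{enumerate}[(i)]
\item A set is \emph{$(n,\eps)$-separated} if any two of its points $z\neq z'$ satisfy $\dist(f^t(z),f^t(z'))\ge\eps$ for some $t\in\{0,\dots,n-1\}$. With $s(n,\eps)$ the largest cardinality of such a set, the \emph{topological entropy} of $f$ is
\[
\htop(f):=\lim_{\eps\to0}\,\limsup_{n\to\infty}\frac{\log s(n,\eps)}n .
\]
\item We call $f$ \emph{minimal} if all its orbits are dense.
\item A \emph{pseudo-rotation} is an area- and orientation-preserving homeomorphism of $\bbD$ that fixes the origin and has no other periodic point.
\end{enumerate}
\end{definition}

Katok \cite{Katok} proved in 1980 that a surface diffeomorphism with positive topological entropy has a horseshoe whenever its derivative is H\"older continuous. Such a map can therefore be neither minimal nor a pseudo-rotation. For these diffeomorphisms this settled Herman's question of whether positive entropy is compatible with minimality (see \cite{BCL} for its history). Soon afterwards, Herman \cite{Herman} found a minimal analytic diffeomorphism with positive entropy in dimension four, and Rees \cite{Rees} found a minimal homeomorphism of $\bbT^2$ with positive entropy. The $C^1$ case lies between the results of Katok and Rees, and to our knowledge the following questions about it have remained open.

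\begin{enumerate}[(A)]
\item Must a $C^1$ diffeomorphism of a compact surface with positive topological entropy have a horseshoe, or at least one periodic point?
\item If not, can it be minimal?
\item Do the answers change for area-preserving maps? In particular, can a $C^1$ pseudo-rotation have positive topological entropy?
\item Does Katok's theorem hold if H\"older continuity of the derivative is weakened to Dini continuity, or to a modulus of continuity such as $\exp(-|\log\rho|^{\gamma})$ with $\gamma<1$?
\end{enumerate}

\noindent
We answer all four. Let $\log_\nu$ and $\exp_\nu$ be the $\nu$-fold iterates of $\log$ and $\exp$, and for $\nu\ge2$ and small $\rho>0$ let
\[
\Upsilon_\nu(\rho):=\rho^{\,1/\log_\nu(1/\rho)} .
\]

\begin{theorem}\label{T.1}
Let $\nu\ge2$ be an integer.
\begin{enumerate}[(i)]
\item There is a minimal area-preserving $C^1$ diffeomorphism $f$ of $\bbT^2$ with $\htop(f)>0$ such that for some $C_f<\infty$ and all sufficiently close $z,z'$,
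\begin{equation}\label{1.2}
|Df(z)-Df(z')|\le C_f\Upsilon_\nu(\dist(z,z')).
\end{equation}
It is the flow map at time $1$ of \eqref{1.1} for a divergence-free $1$-periodic $v$ with $v$ and $\nabla v$ continuous.
\item There is a pseudo-rotation $f$ of $\bbD$ with $\htop(f)>0$ that is a $C^1$ diffeomorphism and satisfies \eqref{1.2}. It coincides with an irrational rotation near the origin and near $\partial\bbD$.
\end{enumerate}
\end{theorem}

{\it Remarks.}
1. The modulus $\Upsilon_\nu$ is much stronger than those in (D). It is a H\"older modulus whose exponent tends to $0$ as slowly as the reciprocal of any prescribed iterated logarithm.
\smallskip

2. By the variational principle and Ruelle's inequality \cite{Ruelle}, the map in (i) has an ergodic measure with one positive and one negative Lyapunov exponent. So Katok's closing lemma for hyperbolic measures also fails for $C^1$ surface diffeomorphisms.
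\smallskip

3. The map in (ii) can be extended by an integrable twist to a larger disc so that it is the identity near the boundary. Hence every compact surface carries an area-preserving $C^1$ diffeomorphism with positive entropy and no hyperbolic periodic point.
\smallskip

4. Our maps are $C^1$ limits of smooth diffeomorphisms of finite order. Topological entropy is therefore not lower semicontinuous on the space of $C^1$ diffeomorphisms of $\bbT^2$.
\smallskip

5. We do not know whether the area itself can have positive entropy in such examples, nor whether $\Upsilon_\nu$ can be replaced by an arbitrary modulus that is weaker than all H\"older moduli.

\bigskip
{\bf Idea of the construction.}
We start from the approach that Elgindi and Zlato\v s \cite{EZ} took to universal mixing. They select a baker's map, whose action on thin strips can be followed exactly, and then produce it by incompressible flows that are affine copies, placed in rectangles, of a single flow on a square. Their flow is singular at the corners because the map has to be exact on the whole square. For topological entropy we only need exactness on a sparse family of strips, so our stream functions can be smooth. We will also run the flow in each very thin rectangle at a moment when the previously constructed dynamics has turned that rectangle into a square. A $C^1$-small perturbation then produces a step of a strongly expanding baker's map. Many such steps turn much thinner rectangles into squares, and this allows us to iterate.

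A baker's map has periodic points, so we always undo it after finitely many steps. The undoing retraces the itinerary, which would halve the entropy at each stage of the iteration. The main new device removes this loss. Every strip is labelled by a \emph{pair} of symbols, and the position of the strip on the torus displays the first symbol on the way out and the second on the way back.

\bigskip
{\bf Discussion of related results and methods.}
Our framework is the approximation by conjugation method of Anosov and Katok \cite{AK}, which Fathi and Herman \cite{FH} adapted to minimality. Conjugacies that are supported on a tower over a small disc, and whose inverses converge to a semiconjugacy onto a rotation, come from Rees \cite{Rees} and B\'eguin, Crovisier, and Le Roux \cite{BCL}. These two papers are the closest to ours, and their maps are homeomorphisms. Minimal dynamics with exponential stretching created by a non-uniformly hyperbolic cocycle appears in Herman's example \cite{Herman}. That $C^1$-small perturbations can release large entropy along orbits which expand and then contract is known from the study of homoclinic tangencies \cite{DN}, and the reverse mechanism underlies the Ma\~n\'e--Bochi theorem \cite{Bochi}.

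Pugh \cite{Pugh} and Bonatti, Crovisier, and Shinohara \cite{BCS} showed in higher dimensions that Pesin's stable manifold theorem fails in class $C^1$. On the other hand, horseshoes do exist in class $C^1$ for hyperbolic measures with positive entropy whose splitting is dominated \cite{Gelfert}. Pseudo-rotations with extremely Liouville rotation numbers are $C^0$-rigid \cite{AFLXZ,Bramham}. Accordingly, our periods cannot be allowed to grow arbitrarily fast, as they usually do in the method of \cite{AK}, and we will have to keep track of the sizes of all conjugacies. Finally, Lin and Tian \cite{LT} recently showed that the intermediate entropy property, which on surfaces follows from Katok's theory, fails for smooth diffeomorphisms in dimensions three and higher.

\section{The Discrete Model}\label{S2}

In this section we work in the square $Q:=[-1,1]^2$ and perform one renormalization of a family of strips. Throughout the paper, $C$ denotes absolute constants and $A$ is a large parameter. An affine map is \emph{round} if the ratio of the singular values of its linear part is at most $2$. The \emph{size} of a smooth diffeomorphism $F$ is
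\[
[F]:=\max_{j=1,2,3}\max\left\{1,\ \|D^jF\|_\infty^{1/j},\ \|D^j(F^{-1})\|_\infty^{1/j}\right\}.
\]
All our estimates on sizes come from Lemma \ref{L.4.1} in the appendix.

\subsection{Strip systems and their moves}

\begin{definition}\label{D.2.1}
Let $\Omega=W\times W$ be a finite set of \emph{letters}, with $N:=|\Omega|\ge4$ and a distinguished letter $0$. Let $0<w\le e^{-A^7}$, let $\theta:=w^{1/A}$, and let $p:\Omega\to\bbR$ satisfy $p(0)=0$. We call $(\Omega,p,w)$ a \emph{strip system of order $A$} if the following hold.
\begin{enumerate}[(a)]
\item $N^{10}\le w^{-1}$.
\item $|p(\omega)-p(\tilde\omega)|\ge3w$ whenever $\omega\ne\tilde\omega$.
\item The elements of $\Omega^4$ can be listed as $\bar\omega_1,\dots,\bar\omega_{N^4}$ so that, with $p$ applied to each entry,
\[
\sum_{j<N^4}|p(\bar\omega_{j+1})-p(\bar\omega_j)|_\infty\le\frac\theta{16}.
\]
\end{enumerate}
For $\omega\in\Omega$ and $(a,b)\in Q$ let
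\[
\sigma^1_\omega(a,b):=(p(\omega)+wa,\,b),\qquad \sigma^2_\omega(a,b):=(b,\,p(\omega)+wa).
\]
The \emph{strip} of \emph{type} $e\in\{1,2\}$ with letter $\omega$ is $\Sigma^e_\omega:=\sigma^e_\omega(Q)$, and its \emph{core} is $\sigma^e_\omega(\frac12Q)$.
\end{definition}

By (c), the diameter of $p(\Omega)$ is at most $\theta/16$. So the strips of either type are pairwise disjoint subsets of $Q$. Fix a smooth function $\chi$ that equals $1$ on $[-\frac12,\frac12]$ and is supported in $(-\frac34,\frac34)$.

\begin{definition}\label{D.2.2}
A \emph{profile} is a smooth $\varphi:[-1,1]\to\bbR$ with $|\varphi|,|\varphi'|\le8\theta$. Given a profile, let
\[
\Psi(a,b):=\chi(a)\chi(b)\int_0^a\varphi(s)\,ds,\qquad X:=(-\partial_b\Psi,\partial_a\Psi).
\]
The \emph{move} of type $e$ with profile $\varphi$ is the time-$1$ map of the vector field on $Q$ that equals $(\sigma^e_\omega)_*X$ on each $\Sigma_\omega^e$ and vanishes elsewhere.
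\end{definition}

A move is area-preserving and compactly supported in the interior of $Q$, and its inverse is the move of the same type with profile $-\varphi$. We have
\begin{equation}\label{2.1}
\|X\|_{C^1}\le C\theta .
\end{equation}
Since $X=(0,\varphi(a))$ on $\frac12Q$, the move acts by
\begin{equation}\label{2.2}
\sigma^e_\omega(a,b)\mapsto\sigma^e_\omega(a,b+\varphi(a))\qquad\text{when $|a|\le\tfrac12$ and $|b|\le\tfrac14$.}
\end{equation}
In the coordinates of $Q$, this is a shear whose slope can be as large as $\theta/w$.

\subsection{A baker's map with two modes}\label{S2.2}

Fix a strip system of order $A$, an integer $K\ge A^{10}$, and a number $r\in[w^{2A^4},w]$. Let $\lambda:=\theta/w$ and let $\mu>1$ solve $\mu-\mu^{-1}=\lambda$. For large $A$ we have
\begin{equation}\label{2.3}
w^{-9/10}\le\lambda\le\mu\le w^{-1}\qquad\text{and}\qquad N^8\le\frac\mu2 .
\end{equation}
Let $d(\bar\omega_j)$ be $\theta^{-1}$ times the sum of the first $j-1$ terms in Definition \ref{D.2.1}(c), plus a constant chosen so that $d(0,0,0,0)=0$. The range of $d:\Omega^4\to\bbR$ contains $0$ and has diameter at most $\frac1{16}$, and for $i\ne j$ we have
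\begin{equation}\label{2.4}
|d(\bar\omega_i)-d(\bar\omega_j)|\ge\frac{|p(\bar\omega_i)-p(\bar\omega_j)|_\infty}\theta\ge\frac3\lambda .
\end{equation}

Let $i_0:=\lceil 2K/A\rceil$ and $K':=K-2-i_0$. Let $W'$ be the set of all \emph{words} $\xi=(\xi_i)_{i\in\bbZ}$ with letters in $\Omega$ such that $\xi_i=0$ unless $i_0<i\le K-2$. The new alphabet is $\Omega':=W'\times W'$, with the pair of zero words as its distinguished letter, and it has $N':=N^{2K'}$ elements. For $\omega'=(\xi^1,\xi^2)\in\Omega'$ let
\begin{equation}\label{2.5}
d_i:=d(\xi^1_{i-1},\xi^2_{i-1},\xi^1_{i+1},\xi^2_{i+1}),\qquad p'(\omega'):=\frac\lambda r\sum_i\mu^{-i}d_i .
\end{equation}
Note that $d_i=0$ unless $i_0\le i\le K-1$. Finally, let $w':=\mu^{-2K}$, so that $w'\le w^K$.

\begin{lemma}\label{L.2.3}
If $A$ is large enough, then $(\Omega',p',w')$ is a strip system of order $2A$.
\end{lemma}

\begin{proof}
Clearly $p'(0)=0$ and $w'\le e^{-(2A)^7}$. From $K'\le(1-\frac1A)K$ we get
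\[
(N')^{10}\le w^{-2K'}\le\lambda^{2K}\le (w')^{-1},
\]
which is (a).

Distinct new letters have distinct sequences $(d_i)$. If these first differ at the index $j\le K-1$, then \eqref{2.4} shows that the two values of $p'$ differ by at least
\[
\frac\lambda r\,\mu^{-j}\left(\frac3\lambda-\frac1{16(\mu-1)}\right)\ge\mu^{-K}\ge3w',
\]
which is (b).

An element of $(\Omega')^4$ is a sequence of symbols from $\Omega^8$ indexed by $i_0+1,\dots,K-2$. List these sequences lexicographically. For each $l\ge1$, at most $N^{8l}$ pairs of neighbors in the list first differ at the index $i_0+l$. For such a pair, the corresponding numbers $d_i$ agree when $i<i_0+l-1$, so the values of $p'$ differ by at most $r^{-1}\mu^{2-i_0-l}$. By \eqref{2.3} and $r^{-1}\le\mu^{4A^4}$, the sum in (c) is at most
\[
r^{-1}\mu^{2-i_0}\sum_{l\ge1}\left(\frac{N^8}\mu\right)^l\le\mu^{2+4A^4-2K/A}\le\frac{\mu^{-K/A}}{16}=\frac{(w')^{1/2A}}{16}.\qedhere
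\]
\end{proof}

We write $\sigma'^e_{\omega'}$ and $\Sigma'^e_{\omega'}$ for the charts and strips of the new system. Many small copies of it will be placed along a diagonal of the square $wQ=\Sigma^1_0\cap\Sigma^2_0$. So fix a sign $\pm$ and define the similarities
\begin{equation}\label{2.6}
\kappa_c(u):=w\big((c,\pm c)+ru\big)\qquad\text{for $c\in8r\bbZ$ with $|c|+r\le\tfrac1{16}$.}
\end{equation}
The next lemma provides the baker's map. Depending on a \emph{mode} $m\in\{1,2\}$, it takes the new strip with letter $(\xi^1,\xi^2)$ through the old strips with letters $\xi_1^m,\xi^m_2,\dots$, and turns it into an approximate square.

\begin{lemma}\label{L.2.4}
Let $A$ be large enough and let $e,m\in\{1,2\}$. There are moves $M_0,\dots,M_K$ of alternating types, with $M_0$ of type $3-e$, such that the maps $B_i:=M_i\circ\dots\circ M_0$ have the following properties for all $c$ as in \eqref{2.6} and all $\omega'=(\xi^1,\xi^2)\in\Omega'$.
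\begin{enumerate}[(i)]
\item For $1\le i\le K$, both $B_{i-1}\kappa_c(\Sigma'^e_{\omega'})$ and $B_i\kappa_c(\Sigma'^e_{\omega'})$ lie in the core of the strip that has the type of $M_i$ and the letter $\xi^m_i$.
\item The map $B_K\circ\kappa_c\circ\sigma'^e_{\omega'}$ is affine and round on $Q$, and its image lies in $\frac w{100}Q$.
\item The profiles of all $M_i$ have $C^3$ norms at most $w^{-CA^4}$, and $[B_i]\le w^{-CK}$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth $\zeta:\bbR\to\bbR$ with $\zeta(s+1)=\zeta(s)+1$, $0\le\zeta'\le2$, and $\zeta=0$ on $[-\frac18,\frac18]$. Let $M_0$ have the profile
\[
\varphi_0(a):=-w\left(\pm8r\,\zeta\Big(\frac a{8r}\Big)+\frac a\mu\right).
\]
The moves $M_1,\dots,M_K$ will share a single profile $\varphi$. We require for each $\bar\omega=(\omega_1,\dots,\omega_4)\in\Omega^4$ that
\begin{equation}\label{2.7}
\varphi(a)=p(\omega_{m+2})-p(\omega_m)+\theta\,(a-d(\bar\omega))\qquad\text{when }|a-d(\bar\omega)|\le\frac1{2\lambda}.
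\end{equation}
To achieve this, first use the same formula on the intervals $|a-d(\bar\omega)|\le\lambda^{-1}$, interpolate linearly between them, and extend by constants. If two neighboring intervals have centers at distance $\Delta$, then \eqref{2.4} shows that the gap between them is at least $\Delta/3$, while the function changes across it by at most $2\theta\Delta+2\theta/\lambda\le\frac83\theta\Delta$. So the function is $8\theta$-Lipschitz, and it is bounded by $\theta$. Convolution with a standard even mollifier supported in $[-\frac1{2\lambda},\frac1{2\lambda}]$ now yields a profile that satisfies \eqref{2.7}.

We have $\|\varphi_0\|_{C^3}\le Cr^{-2}$ and $\|\varphi\|_{C^3}\le C\lambda^2$. Lemma \ref{L.4.1} then gives $[M_0]\le w^{-CA^4}$ and $[M_i]\le w^{-C}$ for $i\ge1$, and (iii) follows from the same lemma and $K\ge A^4$.

Let us now follow the point $\kappa_c\sigma'^e_{\omega'}(a,b)$, with $(a,b)\in Q$. Its coordinate number $3-e$ is $wa_0$, where $a_0:=c_0+rb$ for some $c_0\in\{c,-c\}$, and its coordinate number $e$ is $w(\pm c_0+rp'(\omega')+rw'a)$. By \eqref{2.2}, $M_0$ replaces the latter with $wa_1$, where
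\[
a_1:=rp'(\omega')+rw'a-\frac{a_0}\mu .
\]
Define $a_2,\dots,a_{K+1}$ by
\begin{equation}\label{2.8}
a_{i+1}=a_{i-1}+\lambda(a_i-d_i)\qquad(1\le i\le K).
\end{equation}
The homogeneous recursion has the solutions $\mu^i$ and $(-\mu)^{-i}$. Let
\[
U_i:=\frac{\mu^i-(-\mu)^{-i}}{\mu+\mu^{-1}},\qquad
\gamma_i:=\frac\lambda{\mu+\mu^{-1}}\begin{cases}\mu^i&i\le0,\\(-\mu)^{-i}&i\ge0.\end{cases}
\]
Then $U_0=0$ and $U_1=1$, while $\gamma_{i+1}-\gamma_{i-1}-\lambda\gamma_i$ equals $-\lambda$ for $i=0$ and vanishes otherwise. Therefore
\[
\hat a_i:=\sum_j\big(\gamma_{i-j}-(-\mu)^{-i}\gamma_{-j}\big)d_j
\]
solves \eqref{2.8}, with $\hat a_0=0$ and $\hat a_1=\lambda\sum_j\mu^{-j}d_j=rp'(\omega')$. It follows that
\begin{equation}\label{2.9}
a_i=\hat a_i+(c_0+rb)(-\mu)^{-i}+rw'a\,U_i\qquad(0\le i\le K+1).
\end{equation}
Here $|\hat a_i|\le\frac1{16}(1+\frac3{\mu-1})\le\frac18$, $|c_0+rb|\le\frac1{16}$, and $w'|U_i|\le2\mu^{-K}$. Hence all $|a_i|\le\frac14$, and then \eqref{2.8} gives $|a_i-d_i|\le\frac1{2\lambda}$ for $1\le i\le K$.

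Let $x_i:=p(\xi_i^m)+wa_i$, so that after $M_0$ our point has the coordinates $x_0$ and $x_1$. From \eqref{2.5}, \eqref{2.7}, and \eqref{2.8} we obtain
\[
x_{i-1}+\varphi(a_i)=p(\xi^m_{i+1})+w\big(a_{i-1}+\lambda(a_i-d_i)\big)=x_{i+1}.
\]
Induction on $i$ and \eqref{2.2} now show that $M_i$ keeps the coordinate $x_i$ and replaces $x_{i-1}$ with $x_{i+1}$. Since $|a_i|\le\frac14$ and $|x_{i\pm1}|\le\frac14$, this proves (i).

After $M_K$, the coordinates are $wa_K$ and $wa_{K+1}$, because $\xi^m_K=\xi^m_{K+1}=0$. Since $d_j=0$ for $j\ge K$, we have $|\hat a_K|,|\hat a_{K+1}|\le\mu^{-1}$, so the point lies in $\frac w{100}Q$. By \eqref{2.9}, the map $(a,b)\mapsto(a_K,a_{K+1})$ is affine, with linear part
\[
r\mu^{-K}\left(\begin{pmatrix}0&(-1)^K\\1&0\end{pmatrix}+O(\mu^{-1})\right).
\]
It is therefore round, which proves (ii).
\end{proof}

{\it Remark.} The numbers $a_i$ do not depend on $m$. This is why the same new strips serve both modes.

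\section{Construction of the Diffeomorphisms}\label{S3}

We now place the model into the torus. Fix $\nu\ge2$ and let
\[
A_k:=2^k,\qquad L_k:=\left\lceil\exp_{\nu-1}(A_{k+1}^7)\right\rceil .
\]
We only consider $k\ge k_0$, with $k_0$ large enough depending on $\nu$.

\subsection{Periodic maps carrying a strip system}

Let $q_1$ be a power of $3$, let $q_2\ge 1$ be a power of $5$, and let $q:=q_1q_2$. Let $\alpha\in\mathbb Q^2$ have coordinates whose denominators in lowest terms are $q_1$ and $q_2$, and let $R(z):=z+\alpha$ on $\bbT^2$. Then $R$ has order $q$, and the orbit of $0$ is the lattice $q_1^{-1}\bbZ\times q_2^{-1}\bbZ$. So $R$ cyclically permutes the \emph{cells}, which are the lattice translates of
\[
F:=\left[-\frac1{2q_1},\frac1{2q_1}\right]\times\left[-\frac1{2q_2},\frac1{2q_2}\right].
\]
Let $\Gamma$ be the union of their boundaries, and call their corners the \emph{vertices} of $\Gamma$. We map $Q$ into $\frac14F$ by
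\[
\iota(u):=\big(\delta_1(u_1+u_2),\,\delta_2(u_1-u_2)\big),\qquad\text{where }0<\delta_j\le\frac1{16q_j}.
\]
Given a smooth area-preserving diffeomorphism $H$ of $\bbT^2$, we let
\[
f:=HRH^{-1}\qquad\text{and}\qquad\Phi_t:=HR^t\iota,
\]
so that $f\circ\Phi_t=\Phi_{t+1}$. The first two definitions below also involve a strip system and a number $\eps>0$.

\begin{definition}\label{D.3.1}
A \emph{slot} consists of an interval of integers $J\subseteq[0,q-1]$, a \emph{time} $t\in J$ with $t>\min J$, a \emph{type} $e\in\{1,2\}$, and a \emph{mode} $m\in\{1,2\}$, such that the following hold.
\begin{enumerate}[(S1)]
\item $\Phi_{\min J}$ is a similarity on $Q$.
\item $\Phi_t\circ\sigma^e_\omega$ is affine and round on $Q$ for each $\omega\in\Omega$.
\item If the $m^{\rm th}$ entries of $\omega,\tilde\omega\in W\times W$ differ, then $\dist(\Phi_s(\Sigma^e_\omega),\Phi_s(\Sigma^e_{\tilde\omega}))\ge\eps$ for some $s\in J$.
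\end{enumerate}
\end{definition}

Thus a slot offers an opportunity to make one move cheaply, and it displays one half of the letter of each strip.

\begin{definition}\label{D.3.2}
A \emph{configuration of level $k$} consists of $\alpha,\iota,H$ as above, a strip system of order $A:=A_k$, and $n$ slots with pairwise disjoint intervals, such that the following hold with $L:=L_k$.
\begin{enumerate}[(C1)]
\item $\log_\nu(1/w)\ge A^7$ and $\max\{q,\delta_1^{-1},\delta_2^{-1},[H]\}\le w^{-A}$.
\item $n\ge4AL_kL_{k+1}$, and the slots, taken in chronological order, split into \emph{blocks} of $2L$ slots each.
\item In each block and for $1\le l\le L$, slot number $l$ has mode $1$ and its \emph{mirror} slot, number $2L+1-l$, has mode $2$. Both have type $1$ if $l$ is odd and type $2$ if $l$ is even.
\end{enumerate}
\end{definition}

\begin{lemma}\label{L.3.3}
For some $\eps>0$ there is a configuration of level $k_0$ with $q_2=1$ and with $H=\id$ outside $\{|y|<\frac38\}$.
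\end{lemma}

\begin{proof}
Let $n:=4A_{k_0}L_{k_0}L_{k_0+1}$, let $q=q_1\ge2n$ be a power of $3$, and let $\alpha:=(\frac1q,0)$. Let $W:=\{0,1\}$, let $p$ take the values $0,3w,6w,9w$, and let $\delta_1=\delta_2:=w$, with $w$ to be chosen small. The $l^{\rm th}$ slot has $J=\{2l-2,2l-1\}$ and $t=2l-1$, and its type and mode are dictated by (C3).

Fix a smooth divergence-free field supported in the unit disc that is linear near $0$, with eigenvectors $(1,1)$ and $(1,-1)$ and respective eigenvalues $1$ and $-1$. For each slot, transfer it by a dilation and a translation to the disc of radius $\frac1{4q}$ centered at $t\alpha$. On this disc, let $H$ be its flow map at time $\frac12\log\frac1w$ if the slot has type $1$, and at time $-\frac12\log\frac1w$ if it has type $2$. Let $H=\id$ elsewhere.

For small $w$, the map $H$ is affine on $R^t\iota(Q)$. It stretches the short side of each strip of the slot's type by $w^{-1/2}$ and contracts the long side by the same factor. So (S1) and (S2) hold. Lemma \ref{L.4.1} gives $[H]\le Cq^2w^{-C}$, so (C1) and the conditions in Definition \ref{D.2.1} also hold for small $w$. Having fixed $w$, we obtain (S3) for some $\eps>0$ because distinct strips of one type are disjoint and compact.
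\end{proof}

\subsection{The inductive step}

In the next lemma, primes mark the objects of level $k+1$. Note that $\eps$ does not change.

\begin{lemma}\label{L.3.4}
Given a configuration of level $k$ and a direction $j\in\{1,2\}$, there is a configuration of level $k+1$, with the same $\eps$, that has the following properties.
\begin{enumerate}[(i)]
\item $q'_{3-j}=q_{3-j}$, and $\alpha'$ is obtained by adding $\beta:=1/q_j'\le w/q$ to the $j^{\rm th}$ coordinate of $\alpha$.
\item $H'=H\tilde h$, where $\tilde h$ maps each old cell onto itself, and $\tilde h=\id$ on $\Gamma$ as well as on each new cell that contains a vertex of $\Gamma$. If $j=1$ and $q_2=1$, then $\tilde h=\id$ outside $\{|y|<\frac38\}$.
\item $f'=\Xi_1\Xi_0f$, where $\Xi_0$ and $\Xi_1$ are time-$1$ maps of smooth divergence-free fields with $C^1$ norms at most $C\theta$. Moreover, $\|D^2f\|_\infty+\|D^2f'\|_\infty\le w^{-A^5}$.
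\item $\displaystyle\frac{n'\log N'}{q'}\ge\left(1-\frac7A\right)\frac{n\log N}q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $j=1$, using the sign $+$ in \eqref{2.6}. For $j=2$ one exchanges the roles of $x$ and $y$, of $3$ and $5$, and of $u_1+u_2$ and $u_1-u_2$, and uses the sign $-$.

Let $q_1'$ be the least power of $3$ that is at least $w^{-A^4}$, let $\beta:=1/q_1'$, and let $\alpha':=\alpha+(\beta,0)$. The first coordinate of $\alpha'$ has denominator $q_1'$ in lowest terms, and (i) holds. We apply Section \ref{S2.2} with
\[
K:=L-2\qquad\text{and}\qquad r:=\frac{q_1\beta}{64},
\]
which yields the new strip system.

\smallskip
{\bf Step 1: Keeping the new orbit inside the strips.}
The $R'$-orbit of $0$ drifts slowly across the old cells, but we need it to spend most of its time in the lattice translates of the tiny set $\iota(wQ)$. Use the coordinates $(\bar x,\bar y):=(2q_1x,2q_2y)\in[-1,1]^2$ on $F$. Let $\chi_A$ be a cutoff that equals $1$ for $|\bar x|\le1-\frac1A$, vanishes for $|\bar x|\ge1-\frac1{2A}$, and has $|\chi_A^{(i)}|\le CA^i$ for $i\le4$. Define $T>0$ by
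\[
e^{-T}=\frac{q_1\delta_1w}4 ,
\]
and let $\ell$ be the time-$T$ flow map for the stream function $\bar x\bar y\,\chi_A(\bar x)\chi(\bar y)$, repeated in every cell. Then $\ell$ commutes with $R$, and
\begin{equation}\label{3.1}
\ell(\bar x,\bar y)=(e^{-T}\bar x,e^T\bar y)\qquad\text{when $|\bar x|\le1-\tfrac1A$ and $|\bar y|\le\tfrac12e^{-T}$.}
\end{equation}
In these coordinates the velocity has Lipschitz constant at most $CA^2$, and $T\le(A+2)\log\frac1w$. So Lemma \ref{L.4.1} and (C1) give $[\ell]\le w^{-CA^3}$.

Let $P_s$ be the flow of the divergence-free field $Z:=\ell_*(1,0)$, which has $\|Z\|_{C^2}\le w^{-CA^3}$. Then
\[
g:=\ell R'\ell^{-1}=P_\beta R=RP_\beta .
\]
For $0\le t<q$ let $E_t:=\iota^{-1}P_{t\beta}\,\iota$, so that $g^t\iota=R^t\iota E_t$ on $Q$. Since $\beta\le w^{A^4}$, we have
\begin{equation}\label{3.2}
\|E_t-\id\|_{C^2(Q)}\le w^{-CA^3}\beta\le w^{10}.
\end{equation}
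In particular, $E_t$ maps the core of each strip into that strip. Also, the sets
\[
S_t:=g^t\iota(Q)\subseteq R^t(\tfrac12F)\qquad(0\le t<q)
\]
are pairwise disjoint. Finally, \eqref{3.1} and $2q_1q\beta\le\frac1{2A}$ show that
\begin{equation}\label{3.3}
E_t\text{ is a translation on }Q_0:=\left\{u\in Q\ \Big|\ |u_1+u_2|\le\Big(1-\frac3{2A}\Big)\frac w8\right\},
\end{equation}
because the points of $\iota(Q_0)$ have $|\bar x|\le(1-\frac3{2A})e^{-T}$ and $|\bar y|\le\frac14$.

Define $\iota'$ by $\delta_1':=wr\delta_1e^T=\frac1{16q_1'}$ and $\delta_2':=wr\delta_2e^{-T}$. Call $\tau\in\{0,\dots,q'-1\}$ \emph{good} if $\tau\alpha'=(i\beta,0)$ in $\bbT^2$ for some $i\in\bbZ$ with $2q_1|i|\beta\le1-\frac2A$. For such $\tau$, the number $c:=8ri$ is as in \eqref{2.6}, we have $\kappa_c(Q)\subseteq Q_0$, and \eqref{3.1} gives
\begin{equation}\label{3.4}
\ell\,(R')^\tau\iota'=\iota\,\kappa_c\qquad\text{on }Q.
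\end{equation}
Each admissible $i$ occurs for exactly one $\tau$, so there are at least $(1-\frac3A)\frac{q'}q$ good times. By \eqref{3.4}, $g^\tau(0)\in S_0$ for each good $\tau$, and also for $\tau=q'$. Since the $S_t$ are disjoint, the intervals $[\tau,\tau+q-1]$ with good $\tau$ are disjoint and lie in $[0,q'-1]$.

\smallskip
{\bf Step 2: Inserting the moves.}
Call the first $n_0$ blocks \emph{active}, where $n_0$ is the largest multiple of $2L_{k+1}$ that does not exceed $\frac n{2L}$. By (C2), $n_0\ge(1-\frac1A)\frac n{2L}$. Assign to the active blocks, in chronological order, pairs $(e,m)$ that follow the pattern of types and modes in (C3) for level $k+1$.

For each active block, take the moves $M_0,\dots,M_K$ from Lemma \ref{L.2.4} for its pair $(e,m)$. Put $M_i$ in slot number $3-e+i$ of the block, and $M_i^{-1}$ in the mirror of that slot. By (C3), each move has the type of its slot. Let $G_t$ be the composition, in chronological order, of all the moves whose slots have times at most $t$. The moves of each block cancel, so each $G_t$ is either the identity or one of the maps $B_i$ of the current block. In particular, $G_0=G_{q-1}=\id$.

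Define the area-preserving diffeomorphism
\[
h:=\begin{cases}(g^t\iota)\,G_t\,(g^t\iota)^{-1}&\text{on }S_t\text{ for }0\le t<q,\\ \id&\text{elsewhere,}\end{cases}
\]
and let $\tilde h:=h\ell$ and $H':=H\tilde h$. In each old cell, both $h$ and $\ell$ are supported in the set where $|\bar x|\le1-\frac1{2A}$ and $|\bar y|<\frac34$. A new cell that contains an old vertex lies within distance $\beta\le\frac1{4Aq_1}$ of a vertical line of $\Gamma$. This proves (ii).

By Lemma \ref{L.2.4}(iii) and Lemma \ref{L.4.1}, $[H']\le w^{-CK}\le(w')^{-C}$. Here we used $g^t=\ell(R')^t\ell^{-1}$ to bound $[g^t]$. The numbers $q'$, $1/\delta_1'$, and $1/\delta_2'$ are at most $w^{-CA^4}\le(w')^{-1}$. Also $\log\frac1{w'}\ge L$, so $\log_\nu\frac1{w'}\ge A_{k+1}^7$. Hence (C1) holds at level $k+1$.

\smallskip
{\bf Step 3: The new slots.}
For good $\tau$ and $0\le t<q$, \eqref{3.4} and the definition of $h$ yield
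\begin{equation}\label{3.5}
\Phi'_{\tau+t}=Hh\,g^t\iota\,\kappa_c=\Phi_t\circ E_t\circ G_t\circ\kappa_c\qquad\text{on }Q.
\end{equation}
Take a good $\tau$ and an active block, with pair $(e,m)$ and intervals $J_1,\dots,J_{2L}$. We claim that
\[
J':=\tau+[\min J_1,\max J_{2L}]\qquad\text{and}\qquad t':=\tau+\min J_{L+1}
\]
define a new slot of type $e$ and mode $m$.

At $t=\min J_1$ we have $G_t=\id$, so (S1) follows from \eqref{3.5}, \eqref{3.3}, and the old (S1). At $t=\min J_{L+1}$ we have $G_t=B_K$. Since $\frac w{100}Q\subseteq Q_0$, (S2) follows from the same three facts and Lemma \ref{L.2.4}(ii).

To prove (S3), let $\omega',\tilde\omega'\in\Omega'$ have distinct $m^{\rm th}$ entries $\xi,\tilde\xi$, and pick $i$ with $\xi_i\ne\tilde\xi_i$. These two letters of $W\times W$ differ in the first or in the second entry. In the former case consider the old slot holding $M_i$, which has mode $1$. In the latter case consider the one holding $M_i^{-1}$, which has mode $2$. Let $J$ and $e_0$ be the interval and the type of this slot. For all $s\in J$ we have $G_s\in\{B_{i-1},B_i\}$, so Lemma \ref{L.2.4}(i), \eqref{3.2}, and \eqref{3.5} give
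\[
\Phi'_{\tau+s}(\Sigma'^e_{\omega'})\subseteq\Phi_s(\Sigma^{e_0}_{\xi_i})\qquad\text{and}\qquad
\Phi'_{\tau+s}(\Sigma'^e_{\tilde\omega'})\subseteq\Phi_s(\Sigma^{e_0}_{\tilde\xi_i}).
\]
The old (S3) now yields the new one, and the claim is proved.

The new slots have disjoint intervals. Those coming from a single good time form complete blocks that satisfy (C3), by our assignment of the pairs $(e,m)$. Their total number is
\[
n'\ge\Big(1-\frac3A\Big)\frac{q'}q\,n_0\ge\frac1w\ge\exp_\nu(A^7)\ge4A_{k+1}L_{k+1}L_{k+2},
\]
so (C2) holds as well. Since $\log N'=2K'\log N$, $K'\ge(1-\frac3A)L$, and $n_0\ge(1-\frac1A)\frac n{2L}$, the first of these inequalities also gives (iv).

\smallskip
{\bf Step 4: The size of the perturbation.}
Let $M$ equal $(g^t\iota)G_tG_{t-1}^{-1}(g^t\iota)^{-1}$ on $S_t$ for $1\le t<q$, and the identity elsewhere. Then $hgh^{-1}=Mg$. Indeed, on $S_0\cup\dots\cup S_{q-2}$ this is the definition of $h$. Any other point is fixed by $h$, and $g$ maps it outside $S_1\cup\dots\cup S_{q-1}$, where $h=M=\id$. It follows that
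\[
f'=Hhgh^{-1}H^{-1}=\Xi_1\Xi_0f,\qquad\text{with }\ \Xi_1:=HMH^{-1}\ \text{ and }\ \Xi_0:=HP_\beta H^{-1}.
\]
The map $\Xi_0$ is the time-$1$ map of $\beta H_*Z$, whose $C^2$ norm is at most $w^{-CA^3}\beta\le\theta$.

The map $\Xi_1$ is the time-$1$ map of a sum of divergence-free fields with disjoint supports, one for each slot holding a move and each $\omega\in\Omega$. If the slot has time $t$ and type $e$, $X$ is the field of its move from Definition \ref{D.2.2}, and $\sigma:=\sigma^e_\omega$, then the corresponding term is
\[
(\Phi_t\sigma)_*\tilde X,\qquad\text{where }\tilde X:=(\sigma^{-1}E_t\,\sigma)_*X .
\]
By \eqref{3.2}, $\sigma^{-1}E_t\sigma$ is $Cw^9$-close to the identity in $C^2$. So $\tilde X$ is supported in $Q$, and \eqref{2.1} gives $\|\tilde X\|_{C^1}\le C\theta$. By (S2), $\Phi_t\sigma$ is a round affine map on $Q$, and its image has area at most $1$. Hence the term has $C^1$ norm at most $C\theta$, and so does the sum.

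By Lemma \ref{L.2.4}(iii) and (C1), the $C^2$ norm of the sum is at most $w^{-CA^4}$. Since $[f]\le w^{-CA}$, the bound on second derivatives in (iii) follows, and the proof is finished.
\end{proof}

\subsection{Passing to the limit and the proof of Theorem \ref{T.1}}

Start with Lemma \ref{L.3.3} and apply Lemma \ref{L.3.4} repeatedly, marking the objects of level $k$ by the subscript $k$. For Theorem \ref{T.1}(i) we alternate $j=1$ and $j=2$, and for Theorem \ref{T.1}(ii) we always use $j=1$. The following lemma covers both cases.

\begin{lemma}\label{L.3.5}
The maps $f_k$ converge in $C^1$ to an area-preserving diffeomorphism $f$ of $\bbT^2$ that satisfies \eqref{1.2} and $\htop(f)>0$. It is the flow map at time $1$ of a velocity $v$ as in Theorem \ref{T.1}(i).
\end{lemma}

\begin{proof}
By (C1), $\theta_k\le8^{-k}$. Lemma \ref{L.3.4}(iii) gives $\dist(f_{k+1},f_k)\le C\theta_k$ and
\[
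\|Df_{k+1}-Df_k\|_\infty\le C\theta_k\|Df_k\|_\infty .
\]
So the $Df_k$ are uniformly bounded and $f_k$ converges in $C^1$. The map $f_{k_0}$ is the time-$1$ map of the smooth divergence-free field $(H_{k_0})_*\alpha_{k_0}$. Run this field, and then all the fields from Lemma~\ref{L.3.4}(iii) in their order, on consecutive time intervals of lengths $\frac12,\frac14,\dots$, multiplying each by a rescaled bump function of time with integral $1$. The resulting velocity tends to $0$ in $C^1$ as $t\to1$, and its periodic extension is the desired $v$. In particular, $f$ is an area-preserving $C^1$ diffeomorphism.

To prove \eqref{1.2}, let $\rho:=\dist(z,z')$ be so small that $\Upsilon_\nu$ is increasing on $(0,\rho]$ and $\Upsilon_\nu(\rho)\ge\rho^{1/2}$. The values of $Df_{k+1}-Df_k$ at $z$ and $z'$ differ by at most $\min\{C_1\theta_k,\,w_k^{-A_k^5}\rho\}$, with $C_1$ independent of $k$. If $\rho\le w_k^{4A_k^5}$, then the second number is at most $w_k\rho^{1/2}\le w_k\Upsilon_\nu(\rho)$. Otherwise (C1) gives
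\[
\Upsilon_\nu(\rho)\ge w_k^{4A_k^5/A_k^7}\ge\theta_k^{1/2},
\]
and the first number is at most $C_1\theta_k^{1/2}\Upsilon_\nu(\rho)$. Summation over $k$ and smoothness of $f_{k_0}$ yield \eqref{1.2}.

Finally, Lemma \ref{L.3.4}(iv) and $\sum_kA_k^{-1}<\infty$ provide $c_*>0$ such that $n\log N\ge c_*q$ at all levels. The intervals of the slots are disjoint, so some slot of level $k$ has
\[
|J|\le T_k:=\left\lceil c_*^{-1}\log N_k\right\rceil .
\]
Let $e$ and $m$ be its type and mode. Choose $\sqrt{N_k}$ letters $\omega$ with distinct $m^{\rm th}$ entries, and one point from each of the sets $\Phi_{\min J}(\Sigma^e_\omega)$. By (S3), these points are $(T_k,\eps)$-separated for $f_k$. Since $N_k\to\infty$, Lemma \ref{L.4.2} shows that $\htop(f)\ge c_*/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.1}]
(i) It remains to prove minimality. By Lemma \ref{L.3.4}(i), the $\alpha_k$ converge to some $\alpha_\infty$, and $|\alpha_\infty-\alpha_k|$ multiplied by the order of $R_k$ tends to $0$. The diameters of the cells also tend to $0$. So the rotation $R_\infty$ by $\alpha_\infty$ has a dense orbit, and it is therefore minimal.

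Each step divides the cells into an odd number of equal parts, so $\Gamma_k\subseteq\Gamma_{k+1}$. By Lemma~\ref{L.3.4}(ii), $H_l^{-1}H_k$ preserves each cell of level $k$ when $l\ge k$. Hence $H_k^{-1}$ converges uniformly to a continuous map $\pi$, and any cell of level $k$ that contains $H_k^{-1}(z)$ also contains $\pi(z)$. From $H_k^{-1}f_k=R_kH_k^{-1}$ we obtain $\pi f=R_\infty\pi$.

Let $\Lambda$ be a non-empty closed $f$-invariant set. Then $\pi(\Lambda)=\bbT^2$. Let $z_*$ be a vertex of $\Gamma_k$, and for $l\ge k$ let $V_l$ be the union of the cells of level $l$ that contain $z_*$. For $k\le i<l$, the map $\tilde h_i$ is the identity on $V_{i+1}\supseteq V_l$. Therefore
\[
\pi^{-1}(z_*)\subseteq H_l(V_l)=H_k(V_l),
\]
and the last set shrinks to the point $H_k(z_*)$ as $l\to\infty$. It follows that $H_k(z_*)\in\Lambda$. The vertices of all levels $l\ge k$ that lie on $\Gamma_k$ are dense in it, and $H_l=H_k$ on $\Gamma_k$. Hence $H_k(\Gamma_k)\subseteq\Lambda$ for all $k$.

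Assume that $\bbT^2\setminus\Lambda$ has a component $O$. For each $k$, the connected set $H_k^{-1}(O)$ misses $\Gamma_k$ and so lies in a single cell. Thus $\pi(O)$ is a point. Since $R_\infty$ has no periodic points, the open sets $f^t(O)$ with $t\in\bbZ$ are pairwise disjoint. This contradicts preservation of area, so $\Lambda=\bbT^2$ and $f$ is minimal.

(ii) Now $q_2=1$ at all levels, and only the widths of the cells tend to $0$. The first two paragraphs above, applied to first coordinates, show that $\alpha_\infty=(\alpha_*,0)$ with $\alpha_*$ irrational, and that there is a continuous $\pi_1:\bbT^2\to\bbR/\bbZ$ with $\pi_1f=\pi_1+\alpha_*$. Hence $f$ has no periodic points. All $H_k$ equal the identity outside $\{|y|<\frac38\}$, so $f=R_\infty$ there.

Cut the torus along $\{y=\frac12\}$ and identify the resulting cylinder with an annulus in $\bbD\subseteq\mathbb C$, by taking $x$ to be the polar angle measured in full turns and $\frac{2y+3}4$ to be the square of the radius. This identification has a constant Jacobian, and it turns $f$ into a rigid irrational rotation near both boundary circles. Extending $f$ by that rotation to the inner disc yields the desired pseudo-rotation.
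\end{proof}

{\it Remark.} A H\"older derivative would require $\theta_k\le w_k^{\gamma}$ with a fixed $\gamma>0$. Every step would then lose a fixed fraction of the rate of expansion, and the limit would have zero entropy, as Katok's theorem demands. With $\theta_k=w_k^{1/A_k}$ the losses are summable.

\section{Appendix: Sizes of Diffeomorphisms and Entropy of Limits}

\begin{lemma}\label{L.4.1}
\begin{enumerate}[(i)]
\item Any two diffeomorphisms satisfy $[F_1\circ F_2]\le2[F_1][F_2]$.
\item Let $X$ be a vector field with $\|DX\|_\infty\le b_1$ and $\|D^2X\|_\infty,\|D^3X\|_\infty\le b_2$, where $b_1,b_2\ge1$. Then its flow map at time $T$ has size at most $2b_2e^{b_1|T|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) With $s:=[F_1][F_2]$, the chain rule bounds the first three derivatives of the composition by $s$, $2s^2$, and $5s^3$. The same holds for its inverse.

(ii) The norms $y_1,y_2,y_3$ of the first three derivatives of the flow map satisfy
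\[
y_1'\le b_1y_1,\qquad y_2'\le b_1y_2+b_2y_1^2,\qquad y_3'\le b_1y_3+3b_2y_1y_2+b_2y_1^3,
\]
with initial values $1,0,0$. So for $t\ge0$ we get $y_1\le e^{b_1t}$, $y_2\le b_2e^{2b_1t}$, and $y_3\le2b_2^2e^{3b_1t}$. The same applies to $-X$.
\end{proof}

\begin{lemma}\label{L.4.2}
Let continuous maps $f_k:\bbT^2\to\bbT^2$ converge uniformly to a homeomorphism $f$. If $\eps>0$, $T_k\to\infty$, and $f_k$ has a $(T_k,\eps)$-separated set with $s_k$ points, then
\[
\htop(f)\ge\liminf_{k\to\infty}\frac{\log s_k}{T_k}.
\]
\end{lemma}

\begin{proof}
Fix $n$ and take a maximal $(n,\frac\eps4)$-separated set for $f$. It yields a cover of $\bbT^2$ by at most $s(n,\frac\eps4)$ sets whose images under $f^0,\dots,f^{n-1}$ have diameters at most $\frac\eps2$. For all large $k$, their images under $f_k^0,\dots,f_k^{n-1}$ have diameters less than $\eps$. Assign to each point a list of elements of the cover that its $f_k$-orbit visits at the times $0,n,2n,\dots$ smaller than $T_k$. Distinct points of a $(T_k,\eps)$-separated set get distinct lists, so
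\[
s_k\le s\big(n,\tfrac\eps4\big)^{\lceil T_k/n\rceil}.
\]
The claim follows after taking logarithms and letting first $k\to\infty$ and then $n\to\infty$.
\end{proof}

\end{document}
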